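\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\newtheorem{remark}[theo]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Explicit strong restricted isometries]{Explicit strong restricted isometries and Euclidean sections with bounded distortion and sub-logarithmic redundancy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every fixed $\gamma>0$ we construct, in deterministic polynomial time, an $m\times n$ matrix with $m=O(n(\log n)^\gamma)$ in which every submatrix formed by half of the rows has condition number $O(\gamma^{-1/2})$. This gives an explicit embedding of $\ell_2^n$ into $\ell_1^m$ with bounded distortion. The smallest dimension previously known for such an embedding was $n\,2^{O((\log\log n)^2)}$, due to Indyk. We deduce explicit frames of the same size for real and complex phase retrieval whose stability constants do not depend on $n$, and a deterministic way to turn any restricted isometry into a strong one. The construction imposes commuting constraints at all scales of sparsity, so that the loss in distortion is paid only once.
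\end{abstract}

\maketitle

\section{Introduction}

The strong restricted isometry property (SRIP) of Voroninski and Xu \cite{VX} asks that a matrix remain well conditioned on sparse vectors after any half of its rows are erased. It guarantees that $\ell_1$ minimization recovers a sparse signal from phaseless measurements, and it was established in \cite{VX} for Gaussian matrices. Here we obtain it without randomness, with levels that do not depend on the dimension and with very few extra rows.

The basic case is the one without sparsity, because a matrix with the SRIP on all of $\R^n$ can be composed with any restricted isometry. Such a matrix is a numerically erasure-robust frame in the sense of Fickus and Mixon \cite{FM}, and it makes real phase retrieval uniformly stable \cite{BW,BCMN}. Its range is also an almost Euclidean section of $\ell_1^m$, that is, a subspace $X\subset\R^m$ whose \emph{distortion}
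\[
\max_{0\ne y\in X}\frac{\sqrt m\,\|y\|_2}{\|y\|_1}
\]
is bounded. Kashin \cite{Kas} and Figiel, Lindenstrauss and Milman \cite{FLM} showed that a random subspace of dimension $n$ has bounded distortion with $m=O(n)$. Finding one explicitly is a long-standing problem (see \cite[Section 2.2]{JS} and \cite[Section 4]{Sza}).

As far as we know, the best explicit constructions in the literature are still two from 2007 (see the account in \cite{GMM}). Indyk \cite{Ind} obtained distortion $1+o(1)$ with $m=n\,2^{O((\log\log n)^2)}$. Guruswami, Lee and Razborov \cite{GLR} obtained $m=O(n)$, with the unbounded distortion $(\log n)^{O(\log\log\log n)}$. Bounded distortion and $m=O(n)$ can be had together if $n^{\delta}$ random bits are allowed \cite{GLW,IS}. Without randomness, bounded distortion was not known even with a polylogarithmic redundancy $m/n$. We show that the redundancy can be an arbitrarily small power of $\log n$.

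As in \cite{Ind,GLR}, we divide the possible sparsities of a vector into $O(\log\log n)$ scales and treat each scale by an uncertainty principle on suitable blocks of coordinates. Choosing the blocks with extractors is an idea of \cite{Ind}, and imposing linear constraints on the blocks is an idea of \cite{GLR}. In both papers the scales are treated one after another, and the losses accumulate. Our constraints are convolutions on a common abelian group, and different scales act on different factors of a small auxiliary tensor product. They therefore commute, which has two consequences. First, if each scale removes a fraction $1/L$ of the dimension, then $T$ scales leave a fraction $(1-1/L)^T$, even when $T$ is far larger than $L$. Second, the dual vectors that certify the different scales are almost orthogonal. As a result the distortion is $O(\sqrt L)$, independently of $T$.

Section 2 states the results. Section 3 collects the tools that we quote. Section 4 contains the construction and the almost orthogonality estimate, which is the main step. The theorems are proved in Section 5, and Section 6 discusses what remains open.

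\section{Main results}

We write $[m]=\{1,\ldots,m\}$, and $A_I$ for the submatrix of $A$ with rows in $I$. Unmarked norms are Euclidean or operator norms, and $\log$ has base $2$. The letters $c,C$ denote positive constants that may change from line to line and depend only on their subscripts. A matrix is \emph{explicit} if a deterministic algorithm outputs it in time polynomial in $n$, the other parameters being fixed.

Following \cite{VX}, $A\in\R^{m\times n}$ has the SRIP of order $k$ and levels $\theta_-,\theta_+$ if $\theta_-\|x\|^2\le\|A_Ix\|^2\le\theta_+\|x\|^2$ for all $k$-sparse $x$ and all $|I|\ge m/2$. We allow any fixed rate of erasures.

\begin{defi}
A matrix $A\in\R^{m\times n}$ is $(\alpha,\theta)$-robust if
\[
\theta\|x\|^2\le\|A_Ix\|^2\le\|x\|^2
\]
for all $x\in\R^n$ and all $I\subseteq[m]$ with $|I|\ge\alpha m$.
\end{defi}

\begin{theo}\label{th:main}
Let $\alpha,\gamma\in(0,1)$. For every $n\ge2$ there is an explicit $(\alpha,c_\alpha\gamma)$-robust matrix $A\in\R^{m\times n}$ with
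\[
m\le C_{\alpha,\gamma}\,n(\log n)^\gamma .
\]
For $\alpha=1/2$, this matrix has the SRIP of order $n$ and levels $c\gamma$ and $1$, and
\begin{equation}\label{eq:l1}
c\sqrt\gamma\,\|x\|_2\le\frac1{\sqrt m}\|Ax\|_1\le\|Ax\|_2\le\|x\|_2\qquad\text{for all }x\in\R^n.
\end{equation}
\end{theo}

The next theorem applies this to phaseless measurements over either field. For $x,y\in\K^n$, where $\K=\R$ or $\C$, put $\dist(x,y)=\min\{\|x-\omega y\|:\omega\in\K,\ |\omega|=1\}$. Absolute values of vectors are taken entrywise.

\begin{theo}\label{th:phase}
Let $\gamma\in(0,1)$ and $\K\in\{\R,\C\}$. For every $n\ge2$ there is an explicit $B\in\K^{m\times n}$ with $m\le C_\gamma n(\log n)^\gamma$ such that
\[
c_\gamma\dist(x,y)\le\big\||Bx|-|By|\big\|\le\dist(x,y)\qquad\text{for all }x,y\in\K^n.
\]
\end{theo}

\begin{remark}
Let $\Phi\in\R^{r\times n}$ have the restricted isometry property (RIP) of order $k$ and constant $\delta$, and take $A$ from Theorem \ref{th:main} in dimension $r$ with $\alpha=1/2$. Then $A\Phi$ has $O(r(\log r)^\gamma)$ rows and the SRIP of order $k$ and levels $c\gamma(1-\delta)$ and $1+\delta$. This applies to Bernoulli matrices, which fail the SRIP themselves \cite{VX}, and to explicit restricted isometries such as those of \cite{KM}. In the same way, $A$ makes every Johnson--Lindenstrauss map robust to erasures.
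\end{remark}

\begin{remark}
Composing in two stages, as in \cite{IVW}, gives stable phaseless compressed sensing over both fields. Let $\Phi\in\K^{r\times n}$ have the RIP of order $2k$ and constant $0.4$, and take $B$ from Theorem \ref{th:phase} in dimension $r$. Suppose that $\||B\Phi x_0|-b\|\le\eta$, and let $\hat x$ minimize $\|x\|_1$ subject to $\||B\Phi x|-b\|\le\eta$. Then $\|\hat x\|_1\le\|x_0\|_1$, and $\|\Phi(\hat x-\omega x_0)\|\le2\eta/c_\gamma$ for some $|\omega|=1$. By \cite[Theorems 4.25 and 6.13],
\[
\dist(\hat x,x_0)\le\frac C{\sqrt k}\min_{\|z\|_0\le k}\|x_0-z\|_1+C_\gamma\eta .
\]
\end{remark}

\section{Preliminaries}

{\bf Linear extractors.} We use the extractor of Trevisan \cite{Tre}, built on a linear code, with the parameters of Raz, Reingold and Vadhan \cite{RRV}. Given $r\le\nu$ and $\varepsilon\in(0,1/2)$, it provides linear maps $\Lambda_s:\F_2^\nu\to\F_2^r$, indexed by $s\in\{0,1\}^d$ and each computable in time polynomial in $\nu/\varepsilon$, and a number $k$, where
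\[
d=O(\log^3(\nu/\varepsilon)),\qquad k=r+O(\log^3(\nu/\varepsilon)).
\]
If $g$ is uniform on a set of at least $2^k$ points and $s$ is uniform and independent of $g$, then $(s,\Lambda_sg)$ is within $\varepsilon$ of uniform in total variation.

\begin{lem}\label{le:sub}
Let $\nu$ be large, $\varepsilon=1/\nu$ and $\Delta=2^{\lceil C\log^3\nu\rceil}$ with $C$ large enough. For each $1\le D\le\nu$ one can compute, in time $2^{O(\nu)}$, subspaces $V_1,\ldots,V_\Delta\subseteq\F_2^\nu$ of dimension $D$ with the following property. Suppose that, for each $s$, the set $H_s$ is a union of cosets of $V_s$ and has density at most $\varepsilon$. Then at most $\Delta2^{\nu-D}$ points belong to more than $2\varepsilon\Delta$ of the sets $H_s$.
\end{lem}
\begin{proof}
Take the extractor with $r=\nu-D$ and error $\varepsilon/3$, and choose $C$ so that $\Delta\ge\max(2^d,2^{k-r})$. We may assume that $r\ge1$ and $k\le\nu$, since otherwise the claim is trivial. Taking $g$ uniform on $\F_2^\nu$ shows that at most a fraction $2\varepsilon/3$ of the maps are not onto. Replace those by arbitrary surjections, which leaves the error at most $\varepsilon$. Repeat the maps equally often to get $\Delta$ of them, and put $V_s=\ker\Lambda_s$. The event $g\in H_s$ depends only on $(s,\Lambda_sg)$ and has probability at most $\varepsilon$ when this pair is uniform. So its probability is at most $2\varepsilon$ when $g$ is uniform on any set of at least $2^k$ points.
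\end{proof}

{\bf Character sums.} Let $\psi$ be a multiplicative character of $\F_q$ of order $o>1$, with $\psi(0)=0$. Weil's bound \cite[Theorem 5.41]{LN} states that $|\sum_x\psi(f(x))|\le(r-1)\sqrt q$ if $f$ is monic, has $r$ distinct roots in its splitting field, and is not an $o$th power. The next lemma is the classical moment argument for bilinear character sums (see \cite{Kar}).

\begin{lem}\label{le:weil}
Let $q$ be a power of $2$. Let $W$ be the convolution operator on $\ell_2(\F_q)$ whose eigenvalue on $h\mapsto(-1)^{\Tr(\zeta h)}$ is $\psi(\zeta)$ for $\zeta\ne0$, and $1$ for $\zeta=0$. If $P,P'\subseteq\F_q$ and $|P|\le q^{1/4}$, then
\[
\|\one_{P'}W\one_P\|\le3(|P'|/q)^{1/4}.
\]
\end{lem}
\begin{proof}
The kernel of $W$ is $(\tau\bar\psi(h)+1)/q$, where $\tau$ is a Gauss sum of modulus $\sqrt q$. Let $u$ be a unit vector supported on $P$, and expand $\|\bar\psi*u\|_4^4$ as a sum over quadruples in $P$. If one entry of a quadruple differs from the other three, Weil's bound shows that the corresponding character sum is at most $3\sqrt q$. The remaining quadruples split into two pairs of equal entries. Hence
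\[
\|\bar\psi*u\|_4^4\le3q+3\sqrt q\,\|u\|_1^4\le6q .
\]
By H\"older's inequality the first part of the kernel contributes at most $(6|P'|/q)^{1/4}$. The constant part contributes at most $\sqrt{|P||P'|}/q\le(|P'|/q)^{1/4}$.
\end{proof}

{\bf Expanders.} There is a constant $d_0$ such that for every $M$ one can construct in polynomial time a $d_0$-regular multigraph on $M$ vertices whose nontrivial normalized eigenvalues are at most $1/2$ in modulus (see, for example, \cite{Alon}). Its $r$th power has degree $d_0^r$ and eigenvalue bound $\lambda=2^{-r}$. We use two standard consequences. If a set of vertices has density $\mu$, then at most a fraction $4\lambda^2/\mu$ of all vertices send less than a fraction $\mu/2$ of their edges into it. Also, two sets of densities $\mu,\mu'$ are joined by at least a fraction $\mu\mu'-\lambda\sqrt{\mu\mu'}$ of the directed edges.

{\bf Small dimensions.} Gaussian matrices are robust for every $\alpha$, as Wang \cite{Wang} proved. We recall the argument in the form that we need.

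\begin{lem}\label{le:brute}
An $(\alpha,c_\alpha)$-robust matrix with $n$ columns and at most $C_\alpha n$ rows can be found deterministically in time $2^{C_\alpha n^3}$.
\end{lem}
\begin{proof}
Let $\Gamma$ be a standard Gaussian $m\times n$ matrix, and choose $a$ with $\mathbb P(|\Gamma_{11}|<a)=\alpha/4$. For a fixed unit vector $x$, at most $\alpha m/2$ entries of $\Gamma x$ are below $a$ in modulus, except with probability $e^{-\alpha m/12}$. In that case $\|\Gamma_Ix\|^2\ge a^2\alpha m/2$ for all $|I|\ge\alpha m$. Also $\|\Gamma\|\le3\sqrt m$ with high probability. A union bound over a net shows that $\Gamma/(4\sqrt m)$ is robust with positive probability when $m=C_\alpha n$. This survives, with a smaller $c_\alpha$, when the entries are rounded to multiples of $m^{-2}$. Now search through all such matrices and test all sets $I$.
\end{proof}

\section{Commuting constraints at all scales}

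In this section we prove the following weak form of Theorem \ref{th:main}. Only a small fraction of the rows may be erased, but the level is already independent of $n$.

\begin{prop}\label{pr:core}
Let $L\ge2$ be an integer and $n\ge C_L$. There is an explicit $(1-1/K,\,c/L)$-robust matrix in $\R^{m\times n}$ with
\[
m\le2n(\log n)^{14/L},\qquad K=2^{C(\log\log n)^4}.
\]
\end{prop}

We begin with a lemma that chooses one pattern of signs for many matrices at once. Its proof combines the upper barrier of Batson, Spielman and Srivastava \cite{BSS} with the method of conditional expectations. The symbol $\circ$ denotes the entrywise product.

\begin{lem}\label{le:sign}
Let $\Phi_1,\ldots,\Phi_M\in\C^{\Delta\times w}$ have entries of modulus one, where $w\ge\max(\Delta,\log M)$. In time polynomial in $M$ and $w$ one can find $\sigma\in\{\pm1\}^{\Delta\times w}$ with $\|\sigma\circ\Phi_l\|^2\le Cw$ for all $l$.
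\end{lem}
\begin{proof}
Call $u$ a barrier for a positive semidefinite $\Delta\times\Delta$ matrix $P$ if $u>\|P\|$ and $\tr(u-P)^{-1}\le1/16$. For such $u$ and for $\delta\ge16$, put
\[
R=(u+\delta-P)^{-1},\qquad Z_\delta=\frac{R^2}{\delta\tr R^2}+R .
\]
Then $\tr Z_\delta\le1/8$ and $\|Z_\delta\|\le2/\delta$. If $v\ne0$ and $v^*Z_\delta v\le1$, then $u+\delta$ is a barrier for $P+vv^*$. Indeed $v^*Rv<1$, and the Sherman--Morrison formula gives
\[
\tr(u+\delta-P-vv^*)^{-1}=\tr R+\frac{v^*R^2v}{1-v^*Rv}\le\tr R+\delta\tr R^2\le\tr(u-P)^{-1}.
\]

We choose the columns of $\sigma$ in turn. For each $l$ we keep a barrier $u_l$ for the sum of $vv^*$ over the columns $v$ of $\sigma\circ\Phi_l$ chosen so far, starting from $u_l=16\Delta$. A new column $\tau\in\{\pm1\}^\Delta$ produces vectors $v_l=\Omega_l\tau$, where the $\Omega_l$ are diagonal unitary matrices. Let $\delta_l(\tau)$ be the least integer $\delta\ge16$ with $v_l^*Z_{l,\delta}v_l\le1$. It is at most $\max(16,2\Delta)$. Considering the term $\delta=\delta_l(\tau)-1$, we see that
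\[
e^{\delta_l(\tau)/64}\le f_l(\tau):=e^{1/4}+\sum_{\delta=16}^{2\Delta}e^{(\delta+1)/64}\exp\Big(\frac\delta{16}\big(\tau^\top\tilde Z_{l,\delta}\tau-1\big)\Big),
\]
where $\tilde Z_{l,\delta}$ is the entrywise real part of $\Omega_l^*Z_{l,\delta}\Omega_l$. This matrix is positive semidefinite, so $f_l$ is convex on $\R^\Delta$. Its eigenvalues $\mu_i$ are at most $2/\delta$ and have sum at most $1/8$. If $g$ has independent $\mathcal N(0,\pi/2)$ entries, then
\[
\E\exp\Big(\frac\delta{16}g^\top\tilde Z_{l,\delta}g\Big)=\prod_i\Big(1-\frac{\pi\delta\mu_i}{16}\Big)^{-1/2}\le e^{\pi\delta/128}\le e^{\delta/32}.
\]
Thus $\E f_l(g)\le C$.

Since $\E|g_i|=1$, every convex function $h$ satisfies $\E h(g_i)\ge\frac12(h(1)+h(-1))$. We can therefore replace the entries of $g$ by signs, one at a time, without increasing the expectation of $\sum_le^{u_l/64}f_l$. These expectations are Gaussian integrals of exponentials of quadratic polynomials, so they have closed forms. It suffices to evaluate them with relative error $O(1/\Delta)$. We obtain $\tau$ for which the update $u_l\mapsto u_l+\delta_l(\tau)$ multiplies $\sum_le^{u_l/64}$ by at most $C$. After $w$ columns, $\max_lu_l\le16\Delta+C(\log M+w)$.
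\end{proof}

{\bf Parameters.} Let $\nu$ be large in terms of $L$, and put $G=\F_2^\nu$. Take $\varepsilon$ and $\Delta$ from Lemma \ref{le:sub}, and let $w=L\Delta$. The symbols $\E_s,\E_t$ denote averages over $[\Delta]$. Define
\[
D_1=\nu,\qquad D_{j+1}=\lceil8D_j/9\rceil,\qquad q_j=2^{D_j},
\]
and let $T$ be the first index with $D_T\le\log^4\nu$. Then $D_{j+1}\le0.9D_j$ for $j<T$, so $T\le7\log\nu$. Since $D_T\ge\frac89\log^4\nu$ and $\log w=O(\log^3\nu)$, any fixed power of $w/\varepsilon$ is smaller than any fixed positive power of $q_T$. We use this without further comment.

{\bf The subspace.} We work with functions $x:G\to(\C^w)^{\otimes T}$, normed by $\|x\|^2=\sum_g\|x(g)\|^2$. For $j\in[T]$ let $V_{j,s}$, $s\in[\Delta]$, be the subspaces of dimension $D_j$ from Lemma \ref{le:sub}. Identify each of them additively with $\F_{q_j}$, and let $\chi_j$ generate the multiplicative characters of that field.

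A character $\xi$ of $G$ restricts on $V_{j,s}$ to $h\mapsto(-1)^{\Tr(\zeta h)}$ for a unique $\zeta$. For $a\in[w]$, put $\Phi_{j,\xi}(s,a)=\chi_j(\zeta)^a$ if $\zeta\ne0$, and $\Phi_{j,\xi}(s,a)=1$ otherwise. Let $U_{j,s,a}$ be the convolution operator on $G$ with eigenvalue $\Phi_{j,\xi}(s,a)$ on $\xi$. It is unitary, and its kernel is supported on $V_{j,s}$. Let $\sigma_j$ be given by Lemma \ref{le:sign} for the $2^\nu$ matrices $\Phi_{j,\xi}$. Set
\[
B_{j,s}=\sum_{a=1}^w\sigma_j(s,a)\,U_{j,s,a}\otimes(e_1e_a^*)^{(j)},\qquad Q_{j,s}=B_{j,s}^*B_{j,s},\qquad X=\bigcap_{j,s}\ker B_{j,s},
\]
where the superscript $(j)$ means that the matrix acts on the $j$th tensor factor.

The operator $B_{j,s}$ acts separately on each coset of $V_{j,s}$ and has norm $\sqrt w$. For $i\ne j$ it commutes with $B_{i,t}$ and $B_{i,t}^*$. At the frequency $\xi$, the family $(B_{j,s})_s$ acts as the matrix $\sigma_j\circ\Phi_{j,\xi}$ on the $j$th factor. Hence
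\begin{equation}\label{eq:bessel}
\E_s\|B_{j,s}y\|^2\le CL\|y\|^2\qquad\text{for all }y.
\end{equation}
Moreover, $x\in X$ exactly when $\hat x(\xi)\in\bigotimes_j\ker(\sigma_j\circ\Phi_{j,\xi})$ for all $\xi$, so
\begin{equation}\label{eq:dim}
\dim_\C X\ge2^\nu(w-\Delta)^T .
\end{equation}

The \emph{$V$-load} of a subset of $G$ is the largest number of its points in one coset of $V$. We have
\[
Q_{j,s}-\mathrm{Id}=\sum_{a\ne b}\sigma_j(s,a)\sigma_j(s,b)\,U_{j,s,a}^*U_{j,s,b}\otimes(e_ae_b^*)^{(j)},
\]
and on each coset Lemma \ref{le:weil} applies to $U_{j,s,a}^*U_{j,s,b}$ with $\psi=\chi_j^{b-a}$. A $w\times w$ block matrix has norm at most $w$ times the largest norm of a block. So if $P$ has $V_{j,s}$-load at most $q_j^{1/4}$ and $P'$ has $V_{j,s}$-load at most $\beta q_j$, then
\begin{equation}\label{eq:local}
\|\one_{P'}(Q_{j,s}-\mathrm{Id})\one_P\|\le3w\beta^{1/4}.
\end{equation}
Taking $P'=P$ gives, for such $P$,
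\begin{equation}\label{eq:iso}
\|B_{j,s}\one_P\|^2=\|\one_PB_{j,s}^*\|^2\le2 .
\end{equation}

{\bf The dual vectors.} Fix $x\in X$ with $\|x\|=1$, and rank the points of $G$ by decreasing $\|x(g)\|$. Put $r_0=0$ and $r_j=2^\nu q_j^{-0.8}$. Let $S_j$ be the set of points with rank in $(r_{j-1},r_j]$, and write
\[
S=S_1\cup\cdots\cup S_T,\qquad z_j=\one_{S_j}x .
\]
Our goal is a lower bound for $\|x-\one_Sx\|$. For $j\ge2$ we have
\begin{equation}\label{eq:sup}
\|z_j(g)\|^2\le1/r_{j-1}\le q_j^{0.9}2^{-\nu}.
\end{equation}

Call a function $y$ \emph{$j$-diffuse} if $j=1$, or if $\|y(g)\|^2\le q_j^{0.95}2^{-\nu}$ for all $g$. If $y$ is $j$-diffuse and each $H_s$ is a $V_{j,s}$-invariant set of density at most $\varepsilon$, then
\begin{equation}\label{eq:sample}
\E_s\|\one_{H_s}y\|^2\le2\varepsilon\|y\|^2+\varepsilon .
\end{equation}
Indeed, for $j=1$ the sets $H_s$ are empty. For $j\ge2$ the exceptional points of Lemma \ref{le:sub} contribute at most $\Delta q_j^{-0.05}\le\varepsilon$.

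Call a coset of $V_{j,s}$ good if it contains at most $q_j^{0.21}$ points of $S_j$ and at most $q_jq_T^{-0.4}$ points of $S$. By Markov's inequality, the other cosets have total density at most $q_j^{-0.01}+q_T^{-0.4}\le\varepsilon$. Let $S_{j,s}$ be the part of $S_j$ that lies in good cosets, and let $z_{j,s}=\one_{S_{j,s}}x$. By \eqref{eq:sample}, and by \eqref{eq:local} applied on the good cosets,
\begin{align}
\E_s\|z_j-z_{j,s}\|^2&\le3\varepsilon,\label{eq:trim}\\
\|\one_S(Q_{j,s}-\mathrm{Id})\one_{S_{j,s}}\|&\le3wq_T^{-0.1}\le\varepsilon.\label{eq:good}
\end{align}
Define
\[
u_j=\E_s\,Q_{j,s}z_{j,s}.
\]

\begin{lem}\label{le:dual}
We have $\ip{u_j,x}=0$, $\ \re\ip{u_j,\one_Sx}\ge\|z_j\|^2-4\varepsilon$, and $\|u_j\|^2\le CL\|z_j\|^2$.
\end{lem}
\begin{proof}
The first claim holds because $B_{j,s}x=0$. By \eqref{eq:good}, $\re\ip{Q_{j,s}z_{j,s},\one_Sx}\ge\|z_{j,s}\|^2-\varepsilon$, and the second claim follows from \eqref{eq:trim}. Finally, the adjoint form of \eqref{eq:bessel} and then \eqref{eq:iso} give $\|u_j\|^2\le CL\,\E_s\|B_{j,s}z_{j,s}\|^2\le2CL\|z_j\|^2$.
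\end{proof}

Adding the $u_j$ by the triangle inequality would cost a factor $\sqrt T$. The next lemma removes this factor.

\begin{lem}\label{le:orth}
If $j\ge i+50$, then $|\ip{u_i,u_j}|\le CL\sqrt\varepsilon$.
\end{lem}
\begin{proof}
Write $q,V_s,B_s,Q_s$ for the objects at scale $i$, and $q',V_t',B_t',Q_t'$ for those at scale $j$. Then $q'\le q^{0.01}$. Since the two scales commute,
\[
\ip{u_i,u_j}=\E_{s,t}\ip{Q_sQ_t'z_{i,s},\,z_{j,t}}.
\]
The functions $B_t'z_{i,s}$ and $Q_t'z_{i,s}$ are supported on $S_{i,s}+V_t'$, whose $V_s$-load is at most $q^{0.21}q'\le q^{1/4}$. So \eqref{eq:local} and \eqref{eq:iso} at scale $i$ apply to them and to their restrictions.

Put $y_t=B_t'z_i$ and $Y_t=Q_t'z_i=B_t'^*y_t$. These do not depend on $s$. They are $i$-diffuse, since for $i\ge2$ the bound \eqref{eq:sup} shows that their squared norm on a coset of $V_t'$ is at most $w^2q'q^{0.9}2^{-\nu}$. By \eqref{eq:bessel} and \eqref{eq:trim},
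\begin{equation}\label{eq:y}
\E_t\|y_t\|^2\le CL,\qquad \E_{s,t}\|y_t-B_t'z_{i,s}\|^2\le CL\varepsilon .
\end{equation}

Let $H_s$ be the union of the cosets of $V_s$ in which $S_j$ has relative density greater than $q'^{-0.01}$. Its density is at most $q'^{-0.79}$. Let $F_{s,t}$ be the union of the cosets of $V_t'$ that contain more than $q'^{0.22}$ points of $H_s$. Its density is at most $q'^{-0.01}\le\varepsilon$. It is invariant under $V_t'$, and also under $V_s$ because $H_s$ is. We split $z_{j,t}$ into three parts.

\emph{The part outside $H_s\cup F_{s,t}$.} Call this part $z'$. Its support has $V_s$-load at most $q'^{-0.01}q$, so \eqref{eq:local} gives
\[
|\ip{(Q_s-\mathrm{Id})Q_t'z_{i,s},z'}|\le3w^2q'^{-1/400}\le\varepsilon .
\]
Since $z_{i,s}$ and $z'$ have disjoint supports, $\ip{Q_t'z_{i,s},z'}=\ip{z_{i,s},(Q_t'-\mathrm{Id})z'}$. By \eqref{eq:good} at scale $j$, this is at most $\varepsilon$ in modulus. The first part therefore contributes at most $2\varepsilon$.

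\emph{The part on $F=F_{s,t}$.} Multiplication by $\one_F$ commutes with both $B_s$ and $B_t'$, so the contribution is
\[
\E_{s,t}\ip{B_s\one_FB_t'z_{i,s},\ B_sB_t'z_{j,t}}.
\]
The right entry has mean square norm at most $CL$, by \eqref{eq:bessel} in $s$ and \eqref{eq:iso} at scale $j$. By \eqref{eq:iso} at scale $i$, the left entry has norm at most
\[
\sqrt2\big(\|\one_Fy_t\|+\|y_t-B_t'z_{i,s}\|\big).
\]
Apply \eqref{eq:sample} for each fixed $t$ and then use \eqref{eq:y}. This shows that the left entry has mean square norm at most $CL\varepsilon$. By Cauchy--Schwarz, the contribution is at most $CL\sqrt\varepsilon$.

\emph{The part on $P=H_s\setminus F_{s,t}$.} Multiplication by $\one_P$ commutes with $B_s$, so the contribution is
\[
\E_{s,t}\ip{B_s\one_PQ_t'z_{i,s},\ B_sz_{j,t}}.
\]
Again the right entry has mean square norm at most $CL$. The set $P$ has $V_t'$-load at most $q'^{0.22}$. Using \eqref{eq:iso} at both scales, we bound the norm of the left entry by
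\[
\sqrt2\,\|\one_PY_t\|+2\|y_t-B_t'z_{i,s}\|.
\]
In view of \eqref{eq:y}, it remains to show that $\E_{s,t}\|\one_PY_t\|^2\le CL\varepsilon$.

We cannot apply \eqref{eq:sample} to $Y_t$ directly, because $\|Y_t\|^2$ may be of order $w$. Instead, let $J_t$ consist of the $\ell=\lfloor q'^{1/4}\rfloor$ points with the largest values of $\|Y_t(g)\|$ in each coset $O$ of $V_t'$. By \eqref{eq:iso},
\[
\|\one_{J_t\cap O}Y_t\|^2\le2\|\one_Oy_t\|^2 .
\]
Consequently $\|Y_t(g)\|^2\le2\|\one_Oy_t\|^2/\ell$ for $g\in O\setminus J_t$, and
\[
\|\one_{P\setminus J_t}Y_t\|^2\le2q'^{0.22}\ell^{-1}\|y_t\|^2\le\varepsilon\|y_t\|^2 .
\]
The function $\one_{J_t}Y_t$ is $i$-diffuse, is independent of $s$, and has squared norm at most $2\|y_t\|^2$. As $P\subseteq H_s$, \eqref{eq:sample} gives
\[
\E_s\|\one_{P\cap J_t}Y_t\|^2\le4\varepsilon\|y_t\|^2+\varepsilon .
\]
Adding the last two bounds and averaging over $t$ completes the proof.
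\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:core}]
Let $u=u_1+\cdots+u_T$. By Lemmas \ref{le:dual} and \ref{le:orth},
\[
\|u\|^2\le100\sum_j\|u_j\|^2+CLT^2\sqrt\varepsilon\le CL .
\]
Put $\rho=\|x-\one_Sx\|$. Since $\ip{u,x}=0$,
\begin{equation}\label{eq:final}
1-\rho^2-4\varepsilon T\le\re\ip{u,\one_Sx}=-\re\ip{u,x-\one_Sx}\le C\sqrt L\,\rho .
\end{equation}
As $\varepsilon T=o(1)$, we get $\rho^2\ge c/L$. The set $S$ consists of the $\lfloor r_T\rfloor$ points where $x$ is largest. So every unit vector of $X$ keeps squared norm at least $c/L$ after at most $r_T$ of its real coordinates are erased, and $r_T\ge2^{\nu-\log^4\nu}$.

For each $j$ and $\xi$, choose $w-\Delta$ orthonormal vectors in $\ker(\sigma_j\circ\Phi_{j,\xi})$. Form their tensor products as in \eqref{eq:dim} and identify $\C$ with $\R^2$. This gives a real matrix with $2^{\nu+1}w^T$ rows and $n_\nu=2^{\nu+1}(w-\Delta)^T$ orthonormal columns, whose range lies in $X$.

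Given $n$, take the largest $\nu$ with $n_\nu\le n$, so that $\nu\le\log n$. Form the block diagonal matrix with $\lceil n/n_\nu\rceil$ copies of this matrix, and keep $n$ of its columns. The result also tolerates $r_T$ erasures, and its number of rows satisfies
\[
m\le2n(1-1/L)^{-T}\le2n\,4^{T/L}\le2n\,\nu^{14/L}.
\]
Since $n<n_{\nu+1}\le2^{\nu+C\log^4\nu}$, we have $m/r_T\le2^{C\log^4\nu}$, as required.

Every step takes time $2^{O(\nu)}$, which is polynomial in $n$. Finite precision is enough. The kernel vectors need only have residual $n^{-C}$, which a QR factorization provides, because an error $o(1)$ in $\ip{u,x}$ is harmless in \eqref{eq:final}. Rounding and rescaling the final matrix changes only $c$.
\end{proof}

\section{Proofs of Theorems \ref{th:main} and \ref{th:phase}}

We first raise the fraction of erasures. The next lemma is the distance amplification of Alon, Edmonds and Luby \cite{AEL}, carried out over the reals.

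\begin{lem}\label{le:ael}
Let $A\in\R^{m\times n}$ be $(1-1/K,\theta)$-robust and let $\alpha\in(0,1)$. Let $r$ be the least integer with $4^r\ge16K/\alpha$, and suppose that $d=d_0^r\le m$. Let $A'\in\R^{d'\times d}$ and $A''\in\R^{d''\times d'}$ be $(\alpha/8,\theta')$-robust. From these one can compute in polynomial time an $(\alpha,\theta\theta'^2)$-robust matrix with $n$ columns and at most $2md''/d$ rows.
\end{lem}
\begin{proof}
Let $M=\lceil m/d\rceil\le2m/d$, and note that $d'\ge d$. Form a $d'$-regular bipartite multigraph with $M$ vertices on each side. It consists of $\lfloor d'/d\rfloor$ copies of the bipartite double cover of the $d$-regular expander of Section 3, completed by arbitrary perfect matchings. The copies supply at least half of the edges at each vertex.

Pad $Ax$ with zeros and cut it into $M$ blocks of length $d$, one for each left vertex. Apply $A'$ to each block and write the $d'$ results on the edges at its vertex. Then apply $A''$ to the $d'$ numbers at each right vertex. This defines a linear map of norm at most $1$ with $Md''$ rows.

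Suppose that at least a fraction $\alpha$ of the rows is kept. Let $R$ be the set of right vertices that keep at least a fraction $\alpha/2$ of their rows. Then $R$ has density at least $\alpha/2$. Call a left vertex good if it sends at least $\alpha d'/8$ edges into $R$. By expansion, the fraction of left vertices that are not good is at most $8\cdot4^{-r}/\alpha\le1/(2K)$. Their blocks contain at most $m/K$ entries of $Ax$, so the good blocks have total squared norm at least $\theta\|x\|^2$. The edges into $R$ then carry at least $\theta\theta'\|x\|^2$, and the kept rows carry at least $\theta\theta'^2\|x\|^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
We apply Lemma \ref{le:ael} in two rounds. In each round, dimensions below a constant threshold are covered by Lemma \ref{le:brute}. Above the threshold,
\[
d\le C_\alpha2^{C(\log\log n)^4}\le n\le m .
\]

In the first round, take $A$ from Proposition \ref{pr:core} with $L=2$, and $A',A''$ from Lemma \ref{le:brute}. For every $\alpha$ and $n\ge2$ this gives an $(\alpha,c_\alpha)$-robust matrix with at most $C_\alpha n(\log n)^7$ rows, in time
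\begin{equation}\label{eq:time}
n^{C}\exp\big(C_\alpha2^{C(\log\log n)^4}\big).
\end{equation}

In the second round, take $A$ from Proposition \ref{pr:core} with $L=\lceil28/\gamma\rceil$, and $A',A''$ from the first round with $\alpha/8$ in place of $\alpha$. Both $\log d$ and $\log d'$ are $O((\log\log n)^4)$. In these dimensions the time \eqref{eq:time} is at most $\exp(2^{O((\log\log\log n)^4)})=n^{o(1)}$. Moreover $d''/d\le C_\alpha(\log\log n)^{C}$. We obtain an explicit $(\alpha,c_\alpha\gamma)$-robust matrix with at most
\[
C_\alpha\,n(\log n)^{\gamma/2}(\log\log n)^C\le C_{\alpha,\gamma}\,n(\log n)^\gamma
\]
rows.

For \eqref{eq:l1}, let $A$ be $(1/2,\theta)$-robust and $\|x\|=1$. The $\lceil m/2\rceil$ smallest entries of $|Ax|$ have squared sum at least $\theta$, so the largest of them is at least $\sqrt{\theta/m}$. At least $m/2$ entries are this large, which gives $\|Ax\|_1\ge\frac12\sqrt{\theta m}$. The upper bounds follow from Cauchy--Schwarz and $\|A\|\le1$.
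\end{proof}

\begin{proof}[Proof of Theorem \ref{th:phase}]
The upper bound holds whenever $\|B\|\le1$. For $\K=\R$, let $B$ be the $(1/2,\theta)$-robust matrix of Theorem \ref{th:main}, and argue as in \cite{VX}. Each entry of $|Bx|-|By|$ has the same modulus as the corresponding entry of $B(x-y)$ or of $B(x+y)$. One of the two cases occurs for at least half of the rows, so $\||Bx|-|By|\|\ge\sqrt\theta\dist(x,y)$.

For $\K=\C$ we use polarization along an expander, an idea of Alexeev, Bandeira, Fickus and Mixon \cite{ABFM}. Let $A\in\R^{m\times n}$ be $(1/100,\theta)$-robust with $\theta=c\gamma$. Then $m>100$, and the robustness inequalities hold for complex vectors too. Take an expander on $[m]$ of constant degree with $\lambda\le1/100$. Writing $p=\sqrt m\,Ax$, we attach to each directed edge $(u,v)$ the four measurements
\[
p_u,\qquad p_v,\qquad p_u+p_v,\qquad p_u+\mathrm ip_v .
\]
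Let $B$ consist of these $O(m)$ rows, divided by $C\sqrt m$ so that $\|B\|\le1$.

By symmetry and scaling, assume that $\|y\|\le\|x\|=1$. Put $p'=\sqrt m\,Ay$ and $\delta=\||Bx|-|By|\|$. Call a vertex $u$ regular if $\sqrt\theta\le|p_u|\le10$ and $|p_u'|\le10$. By robustness and Markov's inequality, at least $0.97m$ vertices are regular. Call an edge good if the moduli of its four measurements for $p$ and for $p'$ differ by at most $C\delta$. For a suitable $C$, all but a fraction $10^{-3}$ of the edges are good. By expansion, any two sets of at least $m/10$ vertices are joined by a good edge.

For regular $u$ put $\omega_u=p_u'/p_u$, so that $|\omega_u|\le C_\gamma$. If $(u,v)$ is a good edge between regular vertices, the polarization identity gives $|p_u\bar p_v-p_u'\bar p_v'|\le C\delta$. Also $\big||p_v|^2-|p_v'|^2\big|\le C\delta$. Hence $|\omega_u\bar\omega_v-1|$ and $\big||\omega_v|^2-1\big|$ are at most $C_\gamma\delta$, and
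\[
|\omega_u-\omega_v|=\big|\omega_u(1-|\omega_v|^2)+\omega_v(\omega_u\bar\omega_v-1)\big|\le C_\gamma\delta .
\]

Consider the $\lceil m/10\rceil$ regular vertices with the smallest $\re\omega_u$, and the $\lceil m/10\rceil$ with the largest. A good edge joins these two sets, so $\re\omega_u$ varies by at most $C_\gamma\delta$ over the other regular vertices. Treating the imaginary part in the same way, we find a set $I$ of at least $m/2$ regular vertices on which $\omega_u$ varies by at most $C_\gamma\delta$.

The set $I$ contains a good edge $(u,v)$. Put $\omega=\omega_v$. Then $\big||\omega|-1\big|\le C_\gamma\delta$, and every entry of $p'-\omega p$ in $I$ is at most $C_\gamma\delta$ in modulus. Therefore
\[
\sqrt\theta\,\|y-\omega x\|\le\|A_I(y-\omega x)\|\le C_\gamma\delta ,
\]
and $\dist(x,y)\le\|y-\omega x\|+\big||\omega|-1\big|\le C_\gamma\delta$.
\end{proof}

\section{Discussion and future directions}

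We have constructed strong restricted isometries, Euclidean sections of $\ell_1$ and phase retrieval frames with constants independent of the dimension and redundancy $(\log n)^\gamma$. This falls short of an explicit form of Kashin's theorem, in which the redundancy is bounded. Apart from a power of $\log\log n$, our redundancy is $(1-1/L)^{-T}$. The number of scales $T$ is of order $\log\log n$ because Lemma \ref{le:weil} covers only sets of size $q^{1/4}$, and a large reduction in $T$ seems to require dense matrices that flatten much less sparse vectors.

Indyk's embedding has distortion $1+o(1)$, while ours has a large constant distortion. We do not know whether distortion close to $1$ is possible with polylogarithmic redundancy. It would also be useful to replace Lemma \ref{le:sign}, which inspects every frequency, by a formula. Finally, our results concern the design of the measurements. They do not address the question in \cite{VX} of recovering a sparse vector efficiently from $O(k\log(n/k))$ phaseless Gaussian measurements.

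\end{document}
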